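\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\C{{\mathbf{C}}}
\renewcommand\H{{\mathbf{H}}}
\newcommand\N{{\mathcal{N}}}
\newcommand\eps{{\varepsilon}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\dist{\operatorname{dist}}
\newcommand\inn{{\mathrm{in}}}
\newcommand\out{{\mathrm{out}}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{question}[subsection]{Question}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[The sharp range of global regularity]{The sharp range of global regularity for wave maps to hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that wave maps from $\R^{1+d}$ to hyperbolic space $\H^m$, $m\geq 2$, are globally regular if and only if $d\leq 2$, and we determine the corresponding range for every locally symmetric target. The new ingredient is finite time blowup from smooth data for wave maps from $\R^{1+3}$ to $\H^2$. The solutions are radial, are self-similar up to isometries of the target, and are found by perturbing an explicit singular wave map. We also show that negative curvature alone does not give global regularity when $d=2$. By prescribing the stress-energy tensor, we construct a complete simply connected surface of curvature at most $-1$ into which wave maps of arbitrarily small energy blow up.
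\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wave maps}

Let $\R^{1+d}$ be Minkowski space with metric $-dt^2+dx^2$, and let $(\N,h)$ be a complete connected smooth Riemannian manifold. A smooth map $\phi$ from a region of $\R^{1+d}$ to $\N$ is a \emph{wave map} if
\begin{equation}\label{wm}
\nabla^\alpha\partial_\alpha\phi=0,
\end{equation}
where $\nabla$ is the pull-back of the Levi-Civita connection. Its conserved \emph{energy} is $\frac12\int_{\R^d}|\partial_t\phi|_h^2+|\nabla_x\phi|_h^2\,dx$. We call $\phi$ \emph{radial} if it depends only on $t$ and $r:=|x|$.

By \emph{classical data} we mean a smooth position and velocity $(\phi_0,\phi_1)$ which equal $(p,0)$ outside a compact set, for some $p\in\N$. We say that $(d,\N)$ is \emph{globally regular} if all classical data on $\R^d$ have a smooth solution on $\R^{1+d}$. The choice of decay condition is immaterial (Lemma \ref{reduce}).

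We realise the hyperbolic plane $\H^2$ as the half-plane $\{(X,Y):Y>0\}$ with metric $(dX^2+dY^2)/Y^2$. Then \eqref{wm} reads
\begin{equation}\label{wmh}
\partial^\alpha(Y^{-2}\partial_\alpha X)=0,\qquad \partial^\alpha\partial_\alpha\log Y=-Y^{-2}\partial^\alpha X\,\partial_\alpha X.
\end{equation}
The dilations $(X,Y)\mapsto(sX,sY)$ are isometries of $\H^2$.

\subsection{The global regularity problem}

For $d=1$ every target is globally regular \cite{gu}. For $d=2$, Tao \cite{tao3} reduced the global regularity of $(2,\H^m)$ to five claims, which he proved in \cite{tao47}. Independent proofs were given by Krieger and Schlag \cite{ks} for $\H^2$, and by Sterbenz and Tataru \cite{st1}, \cite{st2}, whose result covers all Riemannian covers of compact manifolds without harmonic spheres. Radial solutions had been treated in \cite{ctz}, under geometric hypotheses on the target. For spherical targets there is blowup when $d=3$ \cite{shatah} and when $d=2$ \cite{rs}.

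The theorem of \cite{tao3} restricts both the dimension and the target, and one may ask whether either restriction can be dropped.

\begin{question}\label{quest}
\emph{(i)} Is $(d,\H^m)$ globally regular for $d\geq3$ and $m\geq2$? \emph{(ii)} Is $(2,\N)$ globally regular for every complete $\N$ of negative curvature?
\end{question}

Blowup for specially designed targets of variable negative curvature was found by Cazenave, Shatah and Tahvildar-Zadeh \cite{cst} for $d=7$, by Donninger and Glogi\'c \cite{dg} for $d\geq8$, and recently by Wei \cite{wei} for $d=6$. To our knowledge no blowup was known for any negatively curved target when $d\leq5$, nor for hyperbolic space in any dimension. The latter is described as a major open problem in \cite{ghl}.

\subsection{Main results}

We answer both parts of Question \ref{quest} in the negative.

\begin{theorem}[Sharp range]\label{main}
Let $\N$ be a complete locally symmetric space. Then $(d,\N)$ is globally regular if and only if $d=1$, or $d=2$ and $\N$ has non-positive curvature, or $\N$ is flat. In particular, for $m\geq2$, the pair $(d,\H^m)$ is globally regular if and only if $d\leq2$.
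\end{theorem}

The positive assertions here, and the negative ones for targets with some positive curvature, follow from the work cited above. What is new is the failure of regularity for all $d\geq3$ and all non-flat locally symmetric targets of non-positive curvature. It comes from the following result.

\begin{theorem}[Blowup from $\R^{1+3}$ to $\H^2$]\label{three}
There are exponents $a_n>1$ with $a_n\to1$ such that the following holds for each $a=a_n$. For some $\delta>0$ there is a real analytic radial wave map $\Phi=(X,Y)$ from $\{(t,x)\in\R^{1+3}:t<0,\ |x|<(1+\delta)|t|\}$ to $\H^2$ with
\begin{equation}\label{hom}
(X,Y)(st,sx)=s^a(X,Y)(t,x)\qquad\text{for all }s>0.
\end{equation}
For every $T>0$ there are radial classical data of energy $O_n(T)$ whose solution $\phi$ is smooth on $[0,T)\times\R^3$ and equals $\Phi(t-T,x)$ for $|x|\leq T-t$. We have
$$|\partial_t\phi(t,0)|_h=\frac{c_n}{T-t}$$
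with $c_n>0$, and $\phi(t,0)$ leaves every compact subset of $\H^2$ as $t\to T$.
\end{theorem}

\begin{theorem}[Blowup in two dimensions]\label{two}
For every $\eps>0$ there is a complete simply connected smooth surface $\N$, with a base point $p_0$, whose Gauss curvature obeys
$$-C(1+\dist(p,p_0))^{2+\eps}\leq K(p)\leq-1,$$
and for which $(2,\N)$ is not globally regular. More precisely, there are radial classical data of arbitrarily small energy whose solution has a finite lifespan $[0,T)$, with $\dist(\phi(t,0),p_0)\to\infty$ as $t\to T$.
\end{theorem}

\begin{remark}
Theorem \ref{main} applies to closed hyperbolic manifolds, so compactness of the target does not prevent the singularity. By contrast, the harmonic map heat flow from a closed manifold of any dimension into such a target is globally smooth \cite{es}.
\end{remark}

\begin{remark}
We make no claim that these solutions are stable. We do not know whether the growth rate in Theorem \ref{two} is optimal, or whether Question \ref{quest}(ii) has a positive answer for all targets of bounded curvature.
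\end{remark}

We now outline the proofs. Put $\tau:=-t$. In three space dimensions \eqref{wmh} has the explicit solution
\begin{equation}\label{sing}
(X,Y)=(\tau,r),
\end{equation}
which obeys \eqref{hom} with $a=1$. It is smooth across the light cone but singular on the axis $r=0$. The ansatz \eqref{hom} leads to three first order ordinary differential equations in $y=r/\tau$. Near \eqref{sing} we find a two-parameter family of solutions that are smooth at $y=1$. We also find a family that is smooth at $y=0$, in which the singularity is replaced by a core of width $\lambda$. As $\lambda\to0$ the second family spirals towards \eqref{sing}. A degree argument then shows that the two families meet infinitely often, provided that a certain linear equation has no solution analytic at both endpoints. We verify this using Liouville's theorem.

For Theorem \ref{two} we write down an explicit conserved stress-energy tensor. This determines a metric on the $(\tau,r^2)$ half-plane for which $(\tau,x)\mapsto(\tau,|x|^2)$ is a wave map. We check that the metric is negatively curved and puts the tip of the light cone at infinite distance, and then extend it to a complete surface.

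\begin{remark}
Several of these ideas have precedents. Self-similarity up to a target isometry is used in numerical studies of self-gravitating sigma models, for instance in \cite{ehh}. Infinite families of self-similar wave maps to $S^3$ were found by Bizo\'n \cite{bizon}. Matching a concentrated core to a singular solution through an oscillating tail follows Collot, Rapha\"el and Szeftel \cite{crs} and Sandine \cite{sandine}; our core is the isothermal sphere, as in \cite{sandine}. Choosing the stress-energy tensor before the equation is an idea of Tao \cite{taodef}, and the target is recovered from the solution in \cite{wei}.
\end{remark}

\section{Basic theory}

We use the following standard facts (see \cite{ss}). Classical data have a unique maximal smooth solution, which is radial if the data are. Two smooth wave maps with the same data on a ball agree in its domain of dependence. A solution continues past any finite time up to which its first derivatives stay bounded.

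\begin{lemma}[Reductions]\label{reduce}
Suppose that $(d,\N)$ is globally regular.
\begin{itemize}
\item[(i)] All smooth data, with no condition at infinity, have a global smooth solution.
\item[(ii)] $(d',\N)$ is globally regular for $1\leq d'<d$.
\item[(iii)] If $\N'$ is complete and has a totally geodesic isometric immersion into $\N$, then $(d,\N')$ is globally regular.
\end{itemize}
\end{lemma}

\begin{proof}
If $\chi\in C_0^\infty(\R^d)$ equals $1$ on a ball, then $(\phi_0(\chi(x)x),\chi(x)\phi_1(\chi(x)x))$ are classical data which agree with $(\phi_0,\phi_1)$ on that ball. Patching the solutions over larger and larger balls gives (i). For (ii), apply (i) to data independent of $d-d'$ variables; by uniqueness the solution is independent of them too. For (iii), the immersion takes wave maps to wave maps and preserves the size of first derivatives, so the continuation criterion applies.
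\end{proof}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{three}]
The universal cover $\tilde\N$ is a product $\R^k\times\N_-\times\N_+$ of symmetric spaces of Euclidean, non-compact and compact type. If $\N_-$ (respectively $\N_+$) is not a point, then it contains a totally geodesic immersed hyperbolic plane (respectively round two-sphere), associated with any restricted root; see \cite{helgason}. Multiplying the target metric by a constant does not change \eqref{wm}. Now $(3,\H^2)$ is not globally regular by Theorem \ref{three}, and $(2,S^2)$ is not, since smooth blowup solutions are constructed in \cite{rs}. Lemma \ref{reduce} then gives the ``only if'' part.

Conversely, the case $d=1$ is in \cite{gu}. In the other cases we lift the data to $\tilde\N$. If $\N$ is flat, the equation becomes linear. If $d=2$ and the curvature is non-positive, then $\tilde\N$ has a compact quotient \cite{borel}. Any finite energy harmonic map from $\R^2$ to this quotient is constant, since its energy density is subharmonic and integrable. By \cite[Corollary 1.4(B)]{st2}, smooth data with values in a Riemannian cover of a compact manifold with this property have a global smooth solution.
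\end{proof}

The next lemma turns a solution in a cone into a solution of the Cauchy problem.

\begin{lemma}[Truncation]\label{trunc}
Let $d\geq2$ and $0<\delta\leq1$, and let $\Phi$ be a smooth radial wave map on $\{0\leq t<T,\ |x|\leq(1+\delta)(T-t)\}$. Then there are radial classical data whose solution is smooth on $[0,T)\times\R^d$ and equals $\Phi$ for $|x|\leq T-t$. Their energy is at most $2^{d-1}$ times that of $\Phi$ in $\{t=0,\ |x|\leq(1+\delta)T\}$.
\end{lemma}

\begin{proof}
Let $\rho$ be smooth with $0\leq\rho'\leq1$, with $\rho(r)=r$ for $r\leq T$, and with $\rho$ constant for $r\geq(1+\delta)T$. Take the data $(\Phi(0,\rho(r)),\rho'(r)\partial_t\Phi(0,\rho(r)))$. The energy bound follows by a change of variables, since $r\leq2\rho(r)$ on the support of $\rho'$.

The solution $\phi$ agrees with $\Phi$ in the cone for as long as it exists. Suppose that it breaks down at a time $T_*<T$. With $\partial_\pm:=\partial_t\pm\partial_r$ and $j:=(d-1)/2$, equation \eqref{wm} gives
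$$\nabla_\mp(r^j\partial_\pm\phi)=\mp\frac jr\,r^j\partial_\mp\phi.$$
Outside the cone we have $r\geq T-T_*$. Integrate backwards along characteristics until they meet either $t=0$ or the cone. Gronwall's inequality then bounds $\sup_{r\geq T-t}r^j(|\partial_+\phi|_h+|\partial_-\phi|_h)$ uniformly for $t<T_*$. This contradicts the continuation criterion.
\end{proof}

We will also need a classical lemma of Briot and Bouquet, with parameters.

\begin{lemma}[Regular singular points]\label{bb}
Let $v_0(p)\in\C^3$ be holomorphic near $p_0$, and let $f(x,v,p)\in\C^3$ be holomorphic near $(0,v_0(p_0),p_0)$, with $f(0,v_0(p),p)=0$. Suppose that $J:=\partial_vf(0,v_0(p_0),p_0)$ has no positive integer eigenvalue. Then $x\partial_xv=f(x,v,p)$ has a unique solution which is holomorphic in $(x,p)$ near $(0,p_0)$ and has $v(0,p)=v_0(p)$.
\end{lemma}

\begin{proof}
The Taylor coefficients in $x$ are determined recursively, which gives uniqueness. For existence, work in the Banach space of power series $u(x)$ with absolutely summable coefficients and no constant term. Here $(x\partial_x-J)^{-1}$ is bounded. The implicit function theorem solves
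$$u=(x\partial_x-J)^{-1}\big[f(sx,v_0(p)+u,p)-Ju\big]$$
holomorphically near $(s,u,p)=(0,0,p_0)$. Fix a small $s>0$ and set $v:=v_0(p)+u(x/s)$.
\end{proof}

By uniqueness, the solution is real for real $x,p$ whenever $f$ and $v_0$ are real for real arguments.

\section{The profile equations}

From here until Section \ref{match-sec} we take $d=3$, and we write $\tau:=-t$, $y:=r/\tau$ and $\theta:=y\partial_y$. On functions of $y$ we have $r\partial_r=\theta$ and $r\partial_\tau=-y\theta$. For a radial map obeying \eqref{hom}, the quantities
$$A:=\frac{rX_\tau}{Y},\qquad B:=\frac{rX_r}{Y},\qquad D:=\frac{rY_r}{Y}$$
depend only on $y$, and $rY_\tau/Y=y(a-D)$ by Euler's identity. The relation $\partial_rX_\tau=\partial_\tau X_r$ and the two equations \eqref{wmh} become, respectively,
\begin{equation}\label{ode}
\begin{aligned}
\theta A+y\theta B&=(1-D)A+y(a-D)B,\\
y\theta A+\theta B&=-(1-D)B-y(a-D)A,\\
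(1-y^2)\theta D&=A^2-B^2-D-y^2(a-D).
\end{aligned}
\end{equation}
The solution \eqref{sing} corresponds to $a=1$ and $(A,B,D)=(1,0,1)$.

\begin{lemma}[Reconstruction]\label{recon}
Let $a>0$, and let $(A,B,D)$ be a real analytic solution of \eqref{ode} on $(0,1+\delta)$. Suppose that $A/y$, $B$ and $D$ are analytic functions of $y^2$ near $0$, with $D(0)=0$. Then
$$Y:=\tau^a\exp\Big(\int_0^yD(s)\frac{ds}s\Big),\qquad X:=\frac Ya\Big(\frac Ay+B\Big)$$
define a real analytic wave map on $\{|x|<(1+\delta)\tau\}$ obeying \eqref{hom}.
\end{lemma}

\begin{proof}
Analyticity, including at $x=0$, is clear, as are the formulae for $rY_r/Y$ and $rY_\tau/Y$. The one-form $\omega:=(Y/r)(A\,d\tau+B\,dr)$ is homogeneous of degree $a$, and it is closed by the first equation of \eqref{ode}. Its contraction with $\tau\partial_\tau+r\partial_r$ is $aX$, so $\omega=dX$ by Cartan's formula. The other two equations of \eqref{ode} now give \eqref{wmh}.
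\end{proof}

\subsection{Solutions smooth at the light cone}

In terms of $A_\pm:=A\pm B$, the system \eqref{ode} is
\begin{equation}\label{odepm}
\begin{aligned}
(1\pm y)\theta A_\pm&=A_\mp\big[(1-D)\mp y(a-D)\big],\\
(1-y^2)\theta D&=A_+A_--D-y^2(a-D).
\end{aligned}
\end{equation}
With $x=1-y$ this has the form in Lemma \ref{bb}. We take $p=(a,c)$, $p_0=(1,0)$, and the initial value
$$(A_+,A_-,D)|_{y=1}=\Big(e^c,\ ae^{-c},\ \frac{1+a}2\Big).$$
The matrix $J$ has rows $(0,0,0)$, $(0,0,2)$, $(-\frac12,-\frac12,0)$, so its eigenvalues are $0,\pm i$. We obtain a solution holomorphic in $(y,a,c)$ near $(1,1,0)$, which we call the \emph{outer solution}. For $a=1$ it is the constant $(e^c,e^{-c},1)$. Hence for $(a,c)$ near $(1,0)$ it extends to $[\frac12,1]$, depends analytically on the parameters, and has $A>0$.

\subsection{Solutions smooth at the origin}\label{inner-def}

Near $y=0$ we write $B=yAk$ and use the unknown $V:=(A,D,k)$. With $P:=1-D+y^2(a-D)$ and $Q:=1+a-2D$, the system \eqref{ode} becomes
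\begin{equation}\label{odek}
\begin{aligned}
(1-y^2)\theta A&=A(P+y^2kQ),\\
(1-y^2)\theta D&=A^2(1-y^2k^2)-D-y^2(a-D),\\
(1-y^2)\theta k&=-(1-y^2)k-2kP-(1+y^2k^2)Q.
\end{aligned}
\end{equation}
We denote the outer solution in these variables by $V^\out(y;a,c)$. In particular $V^\out(y;1,c)=(\cosh c,1,y^{-1}\tanh c)$, and \eqref{sing} corresponds to
$$V_\infty:=(1,1,0).$$

For $\lambda>0$ substitute $y=\lambda\eta$ and $A=\eta\tilde A$. The resulting system for $(\tilde A,D,k)$ has the form in Lemma \ref{bb}, with $x=\eta^2$, $p=(\lambda^2,a)$, $p_0=(0,1)$, and initial value $(1,0,-\frac{1+a}3)$. The eigenvalues of $J$ are $0,-\frac12,-\frac32$. For small $\lambda$ and $a$ near $1$, this gives the \emph{inner solution} $V^\inn(y;a,\lambda)$ of \eqref{odek}. It meets the conditions at $y=0$ in Lemma \ref{recon}, and $A/y=1/\lambda$ at $y=0$.

The rescaled solution is also defined at $(\lambda,a)=(0,1)$. There it is a solution $V_*(\eta)=(A_*,D_*,k_*)$ of the autonomous system
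\begin{equation}\label{auto}
\theta A=A(1-D),\qquad\theta D=A^2-D,\qquad\theta k=-(3-2D)k-2(1-D),
\end{equation}
where now $\theta=\eta\partial_\eta$. We show in Lemma \ref{spiral} that $V_*$ exists for all $\eta>0$. By continuous dependence, for each fixed $R>0$,
\begin{equation}\label{core}
V^\inn(\lambda R;a,\lambda)\to V_*(R)\qquad\text{as }(\lambda,a)\to(0,1).
\end{equation}

\section{The linearised equation}

Linearise \eqref{odek} at $V=V_\infty$, $a=1$. If $(\alpha,\beta,\gamma)$ is the variation of $V$ and $b$ is that of $a$, then
\begin{equation}\label{lin}
\begin{aligned}
(1-y^2)\theta\alpha&=-(1+y^2)\beta+y^2b,\\
(1-y^2)\theta\beta&=2\alpha-(1-y^2)\beta-y^2b,\\
(1-y^2)\theta\gamma&=-(1-y^2)\gamma+2\beta-b.
\end{aligned}
\end{equation}
The coefficient matrix at $y=0$ is
$$L:=\begin{pmatrix}0&-1&0\\2&-1&0\\0&2&-1\end{pmatrix},$$
with eigenvalues $-1$ and $-\frac12\pm i\mu$, where $\mu:=\sqrt7/2$. Fix an eigenvector $\mathbf e\in\C^3$ for $-\frac12+i\mu$.

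For $b=0$, the system \eqref{lin} has the solutions
$$\Xi(y)=y^{-1/2+i\mu}(\mathbf e+O(y^2)),\qquad\Xi'(y):=(0,0,1/y)$$
on $(0,1)$.\footnote{The prime in $\Xi'$ is a label, not a derivative.} The first is obtained by applying Lemma \ref{bb} to $y^{1/2-i\mu}\Xi$ in the variable $y^2$. The second is $\partial_cV^\out(y;1,0)$. Every real solution with $b=0$ is uniquely of the form $\Re(z\Xi)+x\Xi'$ with $z\in\C$ and $x\in\R$. Such a solution is unbounded as $y\to0$ unless it vanishes.

For $b=1$ we single out two real solutions. The first, $\Xi^\inn$, is holomorphic in $y^2$ near $0$; it is provided by Lemma \ref{bb}. The second, $\Xi^\out:=\partial_aV^\out(y;1,0)$, is holomorphic near $y=1$. Their difference can be written as
\begin{equation}\label{diff}
\Xi^\out-\Xi^\inn=\Re(z_0\Xi)+x_0\Xi'.
\end{equation}

\begin{proposition}[Non-degeneracy]\label{nondeg}
We have $z_0\neq0$.
\end{proposition}

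\begin{proof}
Suppose that $z_0=0$. Then $\Xi^\inn$ and $\Xi^\out$ have the same second component $\beta$. Put $\mathcal D:=(1-y^2)\partial_y$. The second equation of \eqref{lin} says that $\mathcal D(y\beta)=2\alpha-y^2$. The first then gives
$$\mathcal D^2(y\beta)+2(1+y^{-2})y\beta=2y^3.$$
Hence $\psi:=y\beta-y$ solves
\begin{equation}\label{psi}
\mathcal D^2\psi+2(1+y^{-2})\psi=-2/y.
\end{equation}

The only singular points of this linear equation in $\C$ are $0$ and $\pm1$. The function $\psi$ is odd and holomorphic near $0$, so its Taylor series converges in the unit disc. It extends holomorphically across $y=1$ by assumption, and therefore across $y=-1$ by oddness. Thus the radius of convergence exceeds $1$. As there are no further singular points, $\psi$ is entire.

In the variable $x=1/y$ we have $\mathcal D=(1-x^2)\partial_x$, and \eqref{psi} becomes $\mathcal D^2\psi+2(1+x^2)\psi=-2x$. This equation is non-singular at $x=0$, so $\psi$ is bounded near $y=\infty$. By Liouville's theorem $\psi$ is constant, and being odd it is zero. This contradicts \eqref{psi}.
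\end{proof}

\section{Asymptotics of the inner solution}

We first study the core $V_*$, and then follow the inner solution from $y\sim\lambda$ to $y=\frac12$.

\begin{lemma}[The core]\label{spiral}
The solution $V_*$ exists on $(0,\infty)$, and there is a complex number $\kappa\neq0$ such that
$$V_*(\eta)=V_\infty+\Re(\kappa\eta^{-1/2+i\mu}\mathbf e)+O(\eta^{-2/3})\qquad\text{as }\eta\to\infty.$$
\end{lemma}

\begin{proof}
We have $A_*>0$. By \eqref{auto}, the function $q:=\log A_*$ obeys $\theta q=1-D_*$ and
$$\theta^2q+\theta q+e^{2q}-1=0.$$
The quantity $\frac12(\theta q)^2+\frac12e^{2q}-q$ is a proper function of $(q,\theta q)$, and its $\theta$-derivative is $-(\theta q)^2$. So the solution is global, and $(q,\theta q)\to(0,0)$ by LaSalle's principle. The linear equation for $k_*$ in \eqref{auto} then shows that $k_*\to0$.

Thus $v:=V_*-V_\infty$ tends to zero and obeys $\theta v=Lv+O(|v|^2)$. Linear stability gives $v=O(\eta^{-1/3})$, so the quadratic term is $O(\eta^{-2/3})$. Integrating each eigencomponent gives the stated expansion for some $\kappa\in\C$.

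The pair $\bar v:=(A_*-1,D_*-1)$ solves a closed planar system and never vanishes. The linear part of this system is $-\frac12$ plus a matrix which is skew for a suitable Euclidean norm. In that norm $\theta\log|\bar v|=-\frac12+O(\eta^{-1/3})$. Hence $\eta^{1/2}|\bar v|$ has a positive limit, and $\kappa\neq0$.
\end{proof}

\begin{proposition}[Inner asymptotics]\label{asym}
Let $b_0>0$. For sufficiently small $\lambda$ and all $|b|\leq b_0$, the inner solution with $a=1+\lambda^{1/2}b$ exists on $(0,\frac12]$. As $\lambda\to0$ we have, uniformly in $b$,
$$\lambda^{-1/2}\big(V^\inn(\tfrac12)-V_\infty\big)=\Re\big(\kappa\lambda^{-i\mu}\Xi(\tfrac12)\big)+b\,\Xi^\inn(\tfrac12)+o(1).$$
\end{proposition}

\begin{proof}
Implied constants may depend on $b_0$. Put $v:=V^\inn-V_\infty$. When $a=1$, the constant $V_\infty$ solves \eqref{odek}. So for $y\leq\frac12$ and $|v|\leq1$ we have
$$\theta v=Lv+O(|v|^2+y^2|v|+|a-1|).$$
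In this region $u:=(y/\lambda)^{1/2}v$ therefore obeys
\begin{equation}\label{ueq}
\theta u=(L+\tfrac12)u+O\big((\lambda/y)^{1/2}|u|^2+y^2|u|+y^{1/2}\big).
\end{equation}
The matrices $s^{L+1/2}$ are uniformly bounded for $s\geq1$.

Let $R$ be large, and let $\lambda$ be small depending on $R$. By \eqref{core} and Lemma \ref{spiral},
\begin{equation}\label{uinit}
u(\lambda R)=\Re(\kappa R^{i\mu}\mathbf e)+O(R^{-1/6}).
\end{equation}
Suppose that $|u|\leq K$ on an interval $[\lambda R,y_1]$ with $y_1\leq\frac12$. If $R$ is large depending on $K$, then $|v|\leq1$ there, and the quadratic term in \eqref{ueq} has integral $O(K^2R^{-1/2})=O(1)$ against $dy/y$. Duhamel's formula and Gronwall's inequality give $|u|\leq C_1$ on this interval, with $C_1$ independent of $K$ and $R$. Take $K:=2C_1$. By continuity, the solution extends to $y=\frac12$ with $|u|\leq C_1$. Inserting this bound and \eqref{uinit} into Duhamel's formula gives
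\begin{equation}\label{uasym}
u(y)=\Re\big(\kappa(y/\lambda)^{i\mu}\mathbf e\big)+O(R^{-1/6}+y^{1/2})\qquad(\lambda R\leq y\leq\tfrac12).
\end{equation}

To prove the uniform limit, it suffices to show that any sequence $\lambda_n\to0$, $|b_n|\leq b_0$ has a subsequence along which the claim holds. We may assume that $b_n\to b$ and $\lambda_n^{-i\mu}\to\zeta$. The functions $\lambda_n^{-1/2}v_n=y^{-1/2}u_n$ are bounded on compact subsets of $(0,\frac12]$, and there they solve \eqref{lin} up to an error $o(1)$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly on $(0,\frac12]$ to a solution $\tilde v$ of \eqref{lin}. Letting $n\to\infty$ and then $R\to\infty$ in \eqref{uasym}, we find
$$\tilde v(y)=\Re(\kappa\zeta y^{-1/2+i\mu}\mathbf e)+O(1).$$
So $\tilde v-\Re(\kappa\zeta\Xi)-b\,\Xi^\inn$ is a solution of the homogeneous system which is bounded as $y\to0$. It therefore vanishes, and the claim follows.
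\end{proof}

\section{Matching}\label{match-sec}

\begin{proof}[Proof of Theorem \ref{three}]
For a large integer $n$ and for $(b,s,x)$ in a bounded subset of $\R^3$, set
$$\lambda:=e^{-s-2\pi n/\mu},\qquad a:=1+\lambda^{1/2}b,\qquad c:=\lambda^{1/2}x.$$
Then $\lambda^{-i\mu}=e^{i\mu s}$. Since the outer solution is analytic in its parameters,
$$\lambda^{-1/2}\big(V^\out(\tfrac12;a,c)-V_\infty\big)=b\,\Xi^\out(\tfrac12)+x\,\Xi'(\tfrac12)+o(1)$$
as $n\to\infty$. Identify $\C\times\R$ with $\R^3$ through $(z,x')\mapsto\Re(z\Xi(\frac12))+x'\Xi'(\frac12)$. By Proposition \ref{asym} and \eqref{diff}, the continuous maps
$$G_n(b,s,x):=\lambda^{-1/2}\big(V^\inn(\tfrac12;a,\lambda)-V^\out(\tfrac12;a,c)\big)$$
converge locally uniformly to
$$G(b,s,x):=(\kappa e^{i\mu s}-bz_0,\ -bx_0-x).$$

Both $\kappa$ and $z_0$ are non-zero, by Lemma \ref{spiral} and Proposition \ref{nondeg}. So $G$ has a zero $(b_*,s_*,x_*)$ with $b_*=|\kappa|/|z_0|>0$. At this zero, the $b$- and $s$-derivatives of the first component are $-z_0$ and $i\mu b_*z_0$, which are linearly independent over $\R$. Hence the derivative of $G$ is invertible there, and $G$ has degree $\pm1$ on a small ball about this point, on which $b>0$. For large $n$ the map $G_n$ has the same degree, so it has a zero in the ball.

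Let $a_n$ and $\lambda_n$ be the corresponding parameters. Then $a_n>1$ and $a_n\to1$. The inner and outer solutions agree at $y=\frac12$, which is a regular point of \eqref{ode}. Together they form an analytic solution on some interval $(0,1+\delta)$, and Lemma \ref{recon} gives the wave map $\Phi$. On the axis we have
$$Y=\tau^{a_n},\qquad\frac{X_\tau}Y=\frac1{\lambda_n\tau},\qquad\frac{Y_\tau}Y=\frac{a_n}\tau.$$
Thus $|\partial_t\Phi|_h=(a_n^2+\lambda_n^{-2})^{1/2}/\tau$ there, and $Y\to0$ as $\tau\to0$.

Finally, apply Lemma \ref{trunc} to $\Phi(t-T,x)$, with a smaller value of $\delta$. By \eqref{hom}, $|\partial_{t,x}\Phi|_h=O_n(1/T)$ on the initial ball, so the energy is $O_n(T)$.
\end{proof}

\section{The two-dimensional case}

It remains to prove Theorem \ref{two}. This section is independent of Sections 3--6, and we reuse some letters. The starting point is that a conserved radial stress-energy tensor on $\R^{1+2}$ is described by a single potential.

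\begin{lemma}[Prescribing the stress-energy tensor]\label{pres}
Let $M(\tau,w)$ be smooth on a region of the half-plane $w\geq0$, and let it vanish where $w=0$. Suppose that the tensor $h$ with components
\begin{equation}\label{hdef}
h_{\tau\tau}:=4(wM_w)_w-M_{\tau\tau},\qquad h_{\tau w}:=\frac{M_\tau}{2w},\qquad h_{ww}:=\frac{M_{\tau\tau}}{4w}-M_{ww}
\end{equation}
is positive definite. Then $\Phi(\tau,x):=(\tau,|x|^2)$, $x\in\R^2$, is a wave map into the metric $h$. Its energy in the disc $|x|\leq R$ is $2\pi M(\tau,R^2)$.
\end{lemma}

\begin{proof}
The components \eqref{hdef} are smooth up to $w=0$. Regard $M$ as a function of $(\tau,r)$, with $w=r^2$, and let $e:=\frac12(|\Phi_\tau|_h^2+|\Phi_r|_h^2)$. Then \eqref{hdef} gives
$$re=M_r,\qquad r\langle\Phi_\tau,\Phi_r\rangle_h=M_\tau,\qquad\tfrac12(|\Phi_\tau|_h^2-|\Phi_r|_h^2)=M_{rr}-M_{\tau\tau}.$$
The first identity gives the formula for the energy. The vector $\mathcal T:=\nabla_\tau\Phi_\tau-\nabla_r\Phi_r-\Phi_r/r$ obeys
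\begin{align*}
r\langle\mathcal T,\Phi_\tau\rangle_h&=\partial_\tau(re)-\partial_r(r\langle\Phi_\tau,\Phi_r\rangle_h)=0,\\
r\langle\mathcal T,\Phi_r\rangle_h&=\partial_\tau(r\langle\Phi_\tau,\Phi_r\rangle_h)-\partial_r(re)+\tfrac12(|\Phi_\tau|_h^2-|\Phi_r|_h^2)=0.
\end{align*}
For $r>0$ the vectors $\Phi_\tau,\Phi_r$ span the tangent plane, so $\mathcal T=0$. By continuity \eqref{wm} also holds at $r=0$.
\end{proof}

Choose $0<\sigma<1$ with $2(1+\sigma)/(1-\sigma)\leq2+\eps$. Let $\ell(\tau):=\exp(-\tau^{-1/\sigma})$ for $\tau>0$, and $\ell(\tau):=0$ for $\tau\leq0$. Define
\begin{equation}\label{Mdef}
W:=w+\ell(\tau),\qquad\xi:=\log\frac1W,\qquad M:=\xi^{-\sigma}-\tau.
\end{equation}
Note that $M(\tau,0)=0$ for $\tau>0$.

For a small $\delta>0$, let $\Omega$ be obtained from the rectangle $[-2\delta,2\delta]\times[0,16\delta^2]$ by deleting the segment $\{\tau\leq0,\ w=0\}$, on which $W=0$, and rounding off the three remaining corners. We do this so that $\Omega$ contains $(0,\delta]\times[0,4\delta^2]$. Then $\Omega$ is a simply connected surface whose boundary is a single smooth non-compact curve. The function $\xi$ is proper on $\Omega$, and its minimum tends to infinity as $\delta\to0$.

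\begin{proposition}[Geometry of $\Omega$]\label{geom}
If $\delta$ is small enough, then \eqref{hdef} and \eqref{Mdef} define a Riemannian metric $h$ on $\Omega$ with the following properties.
\begin{itemize}
\item[(i)] The Gauss curvature obeys $2\leq-K\leq C\xi^{1+\sigma}$.
\item[(ii)] The geodesic curvature of $\partial\Omega$ is $O(\xi^{(1+\sigma)/2})$.
\item[(iii)] The function $\Theta:=\xi^{(1-\sigma)/2}$ has bounded gradient.
\end{itemize}
\end{proposition}

\begin{proof}
The point is that all $\tau$-derivatives are negligible. Call a function $F$ \emph{tame} if for all $j,k\geq0$ there is a constant $C$, independent of small $\delta$, with
$$|\partial_\tau^j\partial_w^kF|\leq CW^{-k}\xi^C.$$
Tame functions form an algebra which is closed under $\partial_\tau$. For $\tau>0$ put $s:=\tau^{-1/\sigma}$, so that $s\geq\xi$. Then
$$|\ell^{(j)}|/W\lesssim s^Ce^{\xi-s}\lesssim\xi^C.$$
By the chain rule, $\ell/W$ and all real powers of $\xi$ are tame. Hence so are $M_\tau$ and $M_{\tau\tau}$.

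If $F$ is $M_\tau$ or $M_{\tau\tau}$, then $WF/w$ is also tame. Where $w\geq\ell$, this holds because $w$ is comparable to $W$. Where $w<\ell$, write $F/w=\int_0^1F_w(\tau,sw)\,ds$ and note that $sw+\ell$ is comparable to $W$.

Now set $E:=4(wM_w)_w$ and $G:=-M_{ww}$. We have shown that
\begin{equation}\label{errors}
h_{\tau\tau}-E,\qquad Wh_{\tau w},\qquad W(h_{ww}-G)\qquad\text{are tame.}
\end{equation}
Direct differentiation gives
\begin{equation}\label{EG}
G=g(\xi)e^{2\xi},\qquad E=4\sigma(1+\sigma)\xi^{-2-\sigma}e^\xi+4\ell g(\xi)e^{2\xi},
\end{equation}
where $g(\xi):=\sigma\xi^{-1-\sigma}-\sigma(1+\sigma)\xi^{-2-\sigma}$. In particular $WE$ and $W^2G$ are tame, and both are $\gtrsim\xi^{-3}$.

Fix a point $(\tau_1,w_1)\in\Omega$, and let $W_1,\xi_1$ be the values of $W,\xi$ there. We compare $h$ with the frozen metric
$$h_1:=E(\tau_1,w)\,d\tau^2+G(\tau_1,w)\,dw^2$$
in the coordinates $\hat\tau:=(\tau-\tau_1)/W_1^{1/2}$ and $\hat w:=(w-w_1)/W_1$. The components of $h$ in these coordinates are $W_1h_{\tau\tau}$, $W_1^{3/2}h_{\tau w}$ and $W_1^2h_{ww}$, and each $\hat\tau$-derivative gains a factor $W_1^{1/2}$. By \eqref{errors}, the $2$-jets of $h$ and $h_1$ at our point are $O(\xi_1^C)$ and differ by $O(W_1^{1/2}\xi_1^C)$. The diagonal entries of $h_1$ are $\gtrsim\xi_1^{-3}$. So for small $\delta$ we have $\frac12h_1\leq h\leq2h_1$ at this point. Moreover, the Gauss curvatures of $h$ and $h_1$ there differ by $O(W_1^{1/2}\xi_1^C)$, as do the geodesic curvatures of the coordinate lines.

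With $\tau_1$ fixed, use $\xi$ in place of $w$ as a coordinate. Then $h_1=f(\xi)^2d\tau^2+g(\xi)d\xi^2$, where $f^2=E$, and its curvature is
$$-\frac1g\Big(\frac{f''}f-\frac{f'g'}{2fg}\Big).$$
Let $p\in[0,1]$ be the proportion of $E$ contributed by its second term in \eqref{EG}. Then
$$\frac{E'}E=1+p+O(1/\xi),\qquad\frac{E''}E=1+3p+O(1/\xi),\qquad\frac{g'}g=O(1/\xi).$$
Since $f''/f=E''/2E-(E'/2E)^2$, the curvature of $h_1$ is
$$-\frac1g\Big(\frac{1+4p-p^2}4+O(1/\xi)\Big).$$
As $1\leq1+4p-p^2\leq4$ and $g$ is comparable to $\xi^{-1-\sigma}$, this proves (i) for small $\delta$.

In $h_1$ the lines of constant $\tau$ are geodesics, and the lines of constant $w$ have geodesic curvature $g^{-1/2}|f'/f|=O(\xi^{(1+\sigma)/2})$. Outside a compact set $\partial\Omega$ consists of such lines, which gives (ii). Finally, $d\xi=-(dw+\ell'd\tau)/W$, so
$$|d\xi|_h^2\leq\frac2g+\frac{2(\ell'/W)^2}E=O(\xi^{1+\sigma}).$$
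This is (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
We complete $\Omega$ by attaching a half-plane along its boundary. The function $\Theta$ is proper and Lipschitz, so $\partial\Omega$ has infinite length in both directions. Parameterise it by arclength $s\in\R$. In normal coordinates near $\partial\Omega$, with $\nu\leq0$ on $\Omega$, we have
$$h=d\nu^2+J(\nu,s)^2ds^2,\qquad J_{\nu\nu}=-KJ,\qquad J(0,s)=1.$$
Let $\Lambda(s):=C_2\,\xi(0,s)^{(1+\sigma)/2}$. By Proposition \ref{geom} we can choose $C_2$ so that $|J_\nu|\leq\Lambda$ and $2\leq-K\leq\Lambda^2$ at $\nu=0$.

Using a cutoff, extend $-K$ to a smooth function $q(\nu,s)$ on $\nu\geq0$ such that $1\leq q\leq16\Lambda^2$ everywhere, and $q=16\Lambda^2$ for $\nu\geq1/(8\Lambda)$. Extend $J$ by solving $J_{\nu\nu}=qJ$. This function is convex in $\nu$ while it is positive, so $J\geq1-\Lambda\nu\geq\frac34$ for $0\leq\nu\leq1/(4\Lambda)$. At $\nu=1/(4\Lambda)$ we have
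$$J_\nu\geq-\Lambda+\frac1{8\Lambda}\cdot16\Lambda^2\cdot\frac34>0.$$
Hence $J\geq\frac34$ for all $\nu\geq0$.

Let $\N$ be the union of $\Omega$ and the half-plane $\{\nu\geq0\}$, the latter with the metric $d\nu^2+J^2ds^2$. It is a smooth simply connected surface with $K\leq-1$. Extend $\Theta$ to the half-plane so that it is independent of $\nu$, and let $\nu_+$ equal $\nu$ on the half-plane and zero on $\Omega$. Since $J\geq\frac34$, both functions are Lipschitz on $\N$. Their sum is proper, so $\N$ is complete. Moreover, for any fixed base point $p_0$,
$$|K|\lesssim\Theta^{2(1+\sigma)/(1-\sigma)}\lesssim(1+\dist(\cdot,p_0))^{2+\eps}.$$

For $0<T\leq\delta$, Lemma \ref{pres} shows that $\Phi(t,x):=(T-t,|x|^2)$ is a wave map from $\{0\leq t<T,\ |x|\leq2T\}$ to $\N$. By Lemma \ref{trunc} there are radial classical data whose solution $\phi$ is smooth on $[0,T)$ and equals $\Phi$ for $|x|\leq T-t$. Their energy is at most $4\pi M(T,4T^2)$, which tends to zero as $T\to0$. On the axis,
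$$\Theta(\phi(t,0))=(T-t)^{-(1-\sigma)/(2\sigma)}.$$
Since $\Theta$ is Lipschitz, $\dist(\phi(t,0),p_0)\to\infty$ as $t\to T$, and the solution cannot be continued to time $T$.
\end{proof}

\end{document}
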